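\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Reg}{Reg}

\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{remark}[df]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[df]{Proposition}
\newtheorem{lemma}[df]{Lemma}
\newtheorem{theorem}[df]{Theorem}
\newtheorem{corollary}[df]{Corollary}

\title[Counting points of every degree on a curve]{Counting points of every degree on a curve over a number field}
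\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the number of points of degree $d$ and height at most $B$ on a curve over a number field, with no restriction on the curve, the field or $d$. The main term is a power of $B$ if the curve has a map of degree $d$ to the projective line, and a power of $\log B$ otherwise. We identify the exponent and the leading constant in both cases. The logarithmic case rests on a bound for greatest common divisors on abelian varieties, which we prove in every dimension for almost all points. As an example we treat all degrees on a hyperelliptic curve of genus 3.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Previous work on counting algebraic points}
By Northcott's theorem, a curve over a number field has finitely many points of given degree $d$ and height at most $B$. For $d=1$ the growth of their number is classical. Schanuel \cite{Sch79} found a power of $B$ in genus 0, N\'eron \cite{Ner65} found a power of $\log B$ in genus 1, and Faltings \cite{Fal83} showed that the number is bounded in higher genus. For $d>1$ the problem has been solved on the projective line: by Schmidt \cite{Sch95} for quadratic points over $\QQ$, by Masser and Vaaler \cite{MV07} for all degrees and number fields, and by Le Rudulier \cite{LR14} for general adelic heights. Widmer \cite{Wid09} treats projective spaces of large dimension.

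On the line, all points of degree $d$ belong to one linear system. In positive genus they may be spread over infinitely many, of varying dimension. A zeta function counting effective divisors on an arithmetic surface goes back to Arakelov (see \cite{Fal84}), and orders of growth in positive genus have been studied by Su-Ion Ih for elliptic curves and by Alvarado \cite{Alv25}. As far as we know, the published asymptotic formulae for points on curves all have $d=1$ or genus $0$.

In this paper we obtain the asymptotic formula for every genus and every degree. The main difficulty lies in the degrees not exceeding the genus.

\subsection{Relation to parameterised and isolated points}
The question of when there are infinitely many points of degree $d$ was studied by Abramovich and Harris \cite{AH91} and by Frey \cite{Fre94}. Bourdon, Ejder, Liu, Odumodu and Viray \cite{BELOV} deduced from \cite{Fal94} that this happens exactly when some such point lies in a family parameterised by $\PP^1$ or by an abelian variety of positive rank; see also Viray and Vogt \cite{VV24}. Our result is the quantitative form of this criterion. We take from these papers the idea of applying Faltings's theorem to the reducible divisors as well.

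\subsection{Relation to greatest common divisors}
A family parameterised by an abelian variety is in general given only by a rational map. The height of a member is then a N\'eron--Tate height minus the height relative to the base scheme, which is a generalised greatest common divisor in the sense of Silverman \cite{Sil05}. This correction can be unbounded (Remark \ref{rk:unbounded}), so N\'eron's lattice point count does not apply directly.

Silverman showed that Vojta's conjecture forces such corrections to be of lower order. Recent preprints prove this for abelian surfaces \cite{Surf26} and over function fields \cite{Gao26}. We need it over number fields in every dimension, but only for almost all points, and we prove this in Proposition \ref{prop:gcd}. Garcia-Fritz and Pasten \cite{GFP23} and Barrios \cite{Bar24} bound a greatest common divisor by a fixed multiple of the height, using an auxiliary divisor through the subscheme. We apply that device to many translates at once and then average, which makes the multiple arbitrarily small.

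\subsection{Some open problems}
Our formula has no explicit error term, and in low degree it inherits the ineffectivity of Faltings's theorem. It would be interesting to
\begin{itemize}
\item save a power of $\log B$ in Theorem \ref{thm:rigid};
\item count the points of degree $d$ with a prescribed Galois group.
\end{itemize}

\section{Outline}

Let $C$ be a curve over a number field $K$, with Jacobian $J$. A point $x$ of degree $d$ is a prime divisor on $C$. We call it \emph{moving} if $h^0(x)\ge 2$ and \emph{rigid} if $h^0(x)=1$. Write $N_{d,n}(B)$ for the number of such points with $h^0(x)=n$ and height at most $B$, the height being normalised as in Definition \ref{df:count}. We will show that either $N_{d,n}$ vanishes identically, or there is a constant $c_{d,n}>0$ with
\[
N_{d,n}(B)\sim
\begin{cases}
c_{d,n}\,B^{n} & \text{if } n\ge 2,\\
c_{d,1}\,(\log B)^{\rho/2} & \text{if } n=1.
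\end{cases}
\]
Here $\rho$ is the largest rank of an abelian subvariety of $J$ which parameterises a family of effective divisors through a rigid point.

Moving points are counted in Theorem \ref{thm:moving}, by summing Schanuel's theorem over linear systems. Summation over the fibres of a fibration is a familiar method (see \cite{BT98}, \cite{McK02}, \cite{FL17}). It requires an upper bound which is uniform in the fibre, and this is Proposition \ref{prop:uniform}.

Rigid points are counted in Theorem \ref{thm:rigid}. Lemma \ref{lem:cosets} shows that their classes essentially fill finitely many translated lattices. Theorem \ref{thm:almost} shows that on each lattice the height is almost always close to a quadratic form. The two counts are combined in Corollary \ref{cor:main}, and Section \ref{sec:example} makes the result explicit for hyperelliptic curves.

\subsection{Setup and notation}

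\begin{df}
We fix a smooth, projective, geometrically integral curve $C/K$ of genus $g$. A \emph{point of degree $d$} is a closed point whose residue field has degree $d$ over $K$. We fix $d$, and assume that there is such a point $x_0$, since otherwise there is nothing to count. We write $X$ for the $d$-th symmetric power of $C$, and $\cD\subset X\times C$ for the universal divisor. For $e\ge1$, we write $W_e\subset \Pic^e_{C/K}$ for the variety of effective classes.

Divisors on $C$ are defined over $K$, and $\Pic(C)$ is the group of their classes. It is finitely generated, and its degree-zero part $\Pic^0(C)$ has finite index in $J(K)$.
\end{df}

\begin{df}
For a place $v$ of $K$, let $\abs{-}_v$ be the absolute value on $\overline{K}_v$ extending the usual one on $\QQ_v$, and put $n_v=[K_v:\QQ_v]$. An \emph{$M_K$-constant} is a family $(\gamma_v)$ of non-negative real numbers, almost all zero. For families of positive functions we write $\alpha_v\approx\beta_v$ if $\abs{\log(\alpha_v/\beta_v)}$ is bounded by an $M_K$-constant.

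On a reduced projective $K$-scheme, a line bundle generated by sections $s_i$ has the standard metric $\norm{s}_v=\min_i\abs{s/s_i}_v$. Every line bundle $\cF$ is a quotient of two such bundles. An \emph{adelic metric} on $\cF$ is a family of Galois-invariant norms on its fibres over $\overline{K}_v$-points which is $\approx$ a quotient of standard metrics, and is continuous on the points over each finite extension of $K_v$. Any two adelic metrics on $\cF$ are $\approx$ each other; see \cite[Chapter 2]{BG06}. The height of a closed point $x$ is
\[
h_\cF(x)=-\sum_v n_v\sum_{P\in x(\overline{K}_v)}\log\norm{s(P)}_v,
\]
where $s$ generates $\cF$ at $x$. We extend $h_\cF$ additively to zero-cycles.
\end{df}

\begin{df}\label{df:count}
We fix a line bundle $M$ of degree $m>0$ on $C$, with an adelic metric. For an effective divisor $D$ we set $H(D)=\exp(h_M(D)/m)$. We put
\[
N_{d,n}(B)=\#\{x \text{ of degree } d : h^0(x)=n,\ H(x)\le B\}
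\]
and $N_d(B)=\sum_n N_{d,n}(B)$. If rigid points of degree $d$ exist, then $\rho$ denotes the largest rank of $A(K)$, where $A$ runs over the abelian subvarieties of $J$ such that $[x]+A\subset W_d$ for some rigid point $x$ of degree $d$.
\end{df}

For example, let $C\subset\PP^N$ have degree $m$, and let $M=\OO(1)$ with its standard metric. Then $H(x)$ is the absolute Weil height of any of the $d$ geometric points above $x$, raised to the power $d[K:\QQ]/m$.

We write $\omega_r$ for the volume of the unit ball in $\RR^r$. We will use the following two theorems.

\begin{theorem}[Schanuel, Peyre; Cohen, Serre]\label{thm:schanuel}
Let $n\ge2$, and give $\OO(m)$ on $\PP^{n-1}_K$ an adelic metric. The number of rational points with $h_{\OO(m)}\le m\log B$ is asymptotic to $cB^n$, where $c>0$ is Peyre's constant. Only $o(B^n)$ of these points lie in a given thin set.
\end{theorem}
\begin{proof}
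See \cite{Sch79} and \cite[\S6.2]{Pey95} for the first statement, and \cite[\S13.1]{Ser97} for the second.
\end{proof}

\begin{theorem}[Faltings]\label{thm:faltings}
Let $Z$ be a closed subset of an abelian variety $A/K$, and let $G\subset A(K)$ be a subgroup. Then $Z\cap G$ is a finite union of sets $z+(G\cap A'(K))$, where $z\in G$ and $A'\subset A$ is an abelian subvariety with $z+A'\subset Z$.
\end{theorem}
\begin{proof}
See \cite{Fal94}.
\end{proof}

\section{Results for moving points}

For an effective class $L\in\Pic(C)$ of degree $d$, the linear system $\abs{L}$ is a projective space contained in $X$. This section is devoted to the following result, whose proof comes after Lemma \ref{lem:one}.

\begin{theorem}\label{thm:moving}
Let $n\ge2$, and let $\mathcal{L}_n$ be the set of base-point-free classes $L\in\Pic(C)$ of degree $d$ with $h^0(L)=n$. Then
\[
\lim_{B\to\infty}\frac{N_{d,n}(B)}{B^n}=\sum_{L\in\mathcal{L}_n}c(L)<\infty,
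\]
where $c(L)>0$ is Peyre's constant for $\abs{L}$ with the height $H$. If $\mathcal{L}_n$ is empty then $N_{d,n}$ vanishes identically.
\end{theorem}

\subsection{Heights on the symmetric power}
Let $\cN$ be the norm of $M$ along the finite flat map $\cD\to X$. Equivalently, $\cN$ is the Deligne pairing $\langle\OO(\cD),M\rangle$ for the family $X\times C\to X$ (see \cite[\S6]{Del87}). This pairing is bi-additive and commutes with base change. If $\cF$ is pulled back from the base, then $\langle\cF,M\rangle\cong\cF^{\otimes m}$.

\begin{lemma}\label{lem:N}
The bundle $\cN$ is ample, and restricts to $\OO(m)$ on each $\abs{L}$. It has an adelic metric such that $h_\cN(D)=h_M(D)$ for all $D\in X(K)$.
\end{lemma}
\begin{proof}
The pull-back of $\cN$ along the finite surjection $C^d\to X$ is $M\boxtimes\dots\boxtimes M$, so $\cN$ is ample. On $\abs{L}\times C$ we have $\OO(\cD)\cong\OO(1)\boxtimes L$, which gives the restriction to $\abs{L}$.

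The product metric is symmetric, so it descends to $\cN$, and it gives the stated height. Consider its ratio to any adelic metric on $\cN$. On $C^d$ this ratio is continuous and $\approx1$, so it is $\approx1$ on $X$. For a finite extension $E/K_v$, the set $X(E)$ lies in the image of the compact space $C^d(E')$ for some finite $E'/E$. Hence the ratio is also continuous on $X(E)$.
\end{proof}

Fix a symmetric very ample line bundle on $J$, and write $\abs{P}^2$ for the associated N\'eron--Tate height. Write $H(L)$ for the least height of a divisor in $\abs{L}$.

\begin{lemma}\label{lem:NT}
There are constants $c_1,c_2>0$ such that all $D\in X(K)$ satisfy
\[
\abs{[D-x_0]}^2\le c_1h_M(D)+c_2.
\]
For each $s>0$, the sum $\sum_L H(L)^{-s}$ over effective classes of degree $d$ converges.
\end{lemma}
\begin{proof}
The map $D\mapsto[D-x_0]$ is a morphism $X\to J$, and $\cN$ is ample. This gives the inequality. By the Mordell--Weil theorem, the number of $L$ with $H(L)\le B$ is then bounded by a power of $\log B$ for large $B$, so the sum converges.
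\end{proof}

\subsection{A bound which is uniform in the linear system}

\begin{proposition}\label{prop:uniform}
There is a constant $c_3$ such that, for every effective class $L$ of degree $d$ and every $B>0$,
\[
\#\{D\in\abs{L}(K):H(D)\le B\}\le c_3\bigl(B/H(L)\bigr)^{h^0(L)}.
\]
\end{proposition}

For the proof we compare $H$ with a height defined by norms. Fix an adelic metric on $\OO(\cD)$. It induces one on $\OO(D)$ for each $D\in X(K)$. For a global section $f$ of $\OO(D)$ over $K_v$, put
\[
\norm{f}_{v}=\sup_{P\in C(\overline{K}_v)}\norm{f(P)}_v.
\]
This is a norm, and it is ultrametric when $v$ is finite.

\begin{lemma}\label{lem:norms}
There are a constant $c_4\ge1$ and a finite set $S$ of places, containing the infinite ones, with the following property. Let $D_0\in X(K)$, and let $f$ be a non-zero section of $\OO(D_0)$ with divisor of zeros $D$. Then $\norm{f}_v\in\abs{K_v^\times}_v$ for all $v\notin S$, we have $\norm{f}_v=1$ for almost all $v$, and
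\[
c_4^{-1}\frac{H(D)}{H(D_0)}\le\prod_v\norm{f}_v^{n_v}\le c_4\frac{H(D)}{H(D_0)}.
\]
\end{lemma}
\begin{proof}
All constants in this proof are independent of $D_0$ and $f$. Let $1_D$ be the canonical section of $\OO(D)$. We first show that $\norm{1_D}_v\approx1$. The upper bound holds because $1_D$ is the restriction of the fixed section $1_\cD$ on $X\times C$. For the lower bound, fix $d+1$ distinct points $P_j\in C(\overline{K})$. The restrictions of $1_\cD$ to the $X\times\{P_j\}$ have no common zero on $X$. By the Nullstellensatz, the maximum of their norms is $\approx1$.

Let $Z\subset X\times X$ be the reduced closed subscheme of linearly equivalent pairs. Let $p_1,p_2$ be its projections, and let $\cD_1,\cD_2\subset Z\times C$ be the two pull-backs of $\cD$. The bundle $\OO(\cD_2-\cD_1)$ is trivial on each fibre over $Z$. Since $Z$ is reduced, it is the pull-back of a line bundle $\cH$ on $Z$. Pairing with $M$ gives
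\begin{equation}\label{eq:H}
\cH^{\otimes m}\cong p_2^*\cN\otimes p_1^*\cN^{-1}.
\end{equation}
Fix an adelic metric on $\cH$.

We have $f=e\otimes 1_D$, where $e$ is a non-zero $K$-rational vector in the fibre of $\cH$ at $(D,D_0)$. There are now two adelic metrics on $\OO(\cD_2-\cD_1)$, and comparing them gives
\[
\norm{f}_v\approx\norm{e}_v\norm{1_D}_v\approx\norm{e}_v.
\]
Outside a fixed finite set $S$ these relations are equalities, and the metric on $\cH$ is a quotient of standard ones. This gives the first two assertions. Finally, \eqref{eq:H} and Lemma \ref{lem:N} give
\[
\sum_vn_v\log\norm{e}_v=-h_\cH(D,D_0)=\frac{h_M(D)-h_M(D_0)}{m}+O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
We may assume that $T=B/H(L)$ is at least 1. Choose $D_0\in\abs{L}(K)$ with $H(D_0)=H(L)$. Put $V=H^0(C,\OO(D_0))$, $n=\dim V$ and $k=[K:\QQ]$. Give $V\otimes_\QQ\RR$ the norm $\max_{v\mid\infty}\norm{-}_v$, and consider the group
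\[
\Omega=\{f\in V:\norm{f}_v\le1\text{ for all finite }v\}.
\]
By Lemma \ref{lem:norms} and the choice of $D_0$, every non-zero element of $\Omega$ has norm at least $\delta=c_4^{-1/k}$.

Let $D\in\abs{L}(K)$ have $H(D)\le B$, and let $f\in V$ cut out $D$. Put $R=c_5T^{1/k}$. Choose an id\`ele $(a_v)$ with $\abs{a_v}_v=R/\norm{f}_v$ at the infinite places. At the finite places take $\abs{a_v}_v$ as large as possible subject to $\abs{a_v}_v\le1/\norm{f}_v$. Equality holds outside $S$, so Lemma \ref{lem:norms} gives
\[
\prod_v\abs{a_v}_v^{n_v}\gg_S c_5^k/c_4.
\]
Take $c_5$ large in terms of $K$, $S$ and $c_4$. Minkowski's theorem then provides $\alpha\in K^\times$ with $\abs{\alpha}_v\le\abs{a_v}_v$ for all $v$. Thus $D$ is cut out by an element $\alpha f\in\Omega$ of norm at most $R$.

The open balls of radius $\delta/2$ about the elements of $\Omega$ are disjoint. Comparing volumes in dimension $nk$, we see that at most $(1+2R/\delta)^{nk}$ elements have norm at most $R$. Since $n\le d+1$, this is at most $c_3T^n$.
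\end{proof}

\subsection{Summing over linear systems}

\begin{lemma}\label{lem:one}
Let $L\in\Pic(C)$ have degree $d$ and $h^0(L)=n\ge2$. If $L$ has a base point, then $\abs{L}$ contains no prime divisor. Otherwise, the number of prime divisors in $\abs{L}$ of height at most $B$ is asymptotic to $c(L)B^n$.
\end{lemma}
\begin{proof}
The fixed part of $\abs{L}$ is defined over $K$ and has degree less than $d$. This gives the first statement.

If $L$ is base-point-free, then $\cD\cap(\abs{L}\times C)$ is a $\PP^{n-2}$-bundle over $C$, so it is geometrically integral. It is finite and flat over $\abs{L}$. Hence the rational points of $\abs{L}$ over which its fibre is not integral form a thin set \cite[\S9.2]{Ser97}. Now apply Lemma \ref{lem:N} and Theorem \ref{thm:schanuel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
By Lemma \ref{lem:one}, the ratio $N_{d,n}(B)/B^n$ is a sum over $L\in\mathcal{L}_n$ of terms tending to $c(L)$. By Proposition \ref{prop:uniform} these terms are at most $c_3H(L)^{-n}$, which is summable by Lemma \ref{lem:NT}. We conclude by dominated convergence.
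\end{proof}

\section{Results on abelian varieties}

In this section $A/K$ is an abelian variety of dimension $a\ge1$. We fix a symmetric very ample line bundle $\cA$ on $A$, with N\'eron--Tate height $\abs{P}^2$. We also fix a Zariski dense, torsion-free subgroup $\Lambda\subset A(K)$ of rank $r$, and put
\[
\Lambda(T)=\{P\in\Lambda:\abs{P}\le T\}.
\]
Then $\#\Lambda(T)$ is asymptotic to a positive multiple of $T^r$. Subgroups of finite index in $\Lambda$ are again Zariski dense. Theorem \ref{thm:faltings} therefore gives
\begin{equation}\label{eq:closed}
\#(Z\cap\Lambda(T))=O_Z(T^{r-1})\quad\text{for every closed } Z\subsetneq A.
\end{equation}

Let $\phi$ be a rational map from $A$ to a projective variety, and let $\cF$ be an ample line bundle with an adelic metric on that variety. The domain $U$ of $\phi$ has complement of codimension at least 2, so $\phi^*\cF$ extends uniquely to a line bundle $\cG$ on $A$. Let $q$ be the quadratic part of the canonical height of $\cG$, so that $h_\cG(P)=q(P)+O(\abs{P}+1)$. At the end of the section we will prove:

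\begin{theorem}\label{thm:almost}
For all $P\in U(K)$ we have
\[
h_\cF(\phi(P))\le q(P)+O(\abs{P}+1).
\]
For each $\epsilon>0$, all but $o(T^r)$ of the points $P\in\Lambda(T)$ lie in $U$ and satisfy
\[
h_\cF(\phi(P))\ge q(P)-\epsilon T^2.
\]
\end{theorem}

\subsection{Heights relative to a subscheme}
Let $Y\subset A$ be the closed subscheme cut out by sections $s_i$ of a line bundle with an adelic metric. For $P\in A(K)$ outside $Y$, put
\[
\lambda_{Y,v}(P)=-\log\max_i\norm{s_i(P)}_v,\qquad h_Y(P)=\sum_vn_v\lambda_{Y,v}(P).
\]
We scale the metric so that $\lambda_{Y,v}\ge0$. By \cite[\S2]{Sil87}, the following hold up to $M_K$-constants:
\begin{itemize}
\item $\lambda_{Y,v}$ depends only on $Y$, commutes with pull-back, and vanishes if $Y$ is empty;
\item $\lambda_{Y\cap Y',v}=\min(\lambda_{Y,v},\lambda_{Y',v})$;
\item $\lambda_{Y,v}\le\lambda_{Y',v}$ if $Y\subset Y'$ as schemes.
\end{itemize}

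\begin{lemma}\label{lem:translates}
Let $Y$ be non-empty and of codimension at least 2. There is a constant $c_Y$ with the following property. For each $N\ge1$ there are $t_1,\dots,t_N\in\Lambda$ and a closed subset $Z\subsetneq A$, containing every $Y-t_i$, such that
\[
\sum_{i=1}^Nh_Y(P+t_i)\le c_Y\sqrt N\,\abs{P}^2+O_N(1)\quad\text{for all } P\in A(K)\setminus Z.
\]
\end{lemma}
\begin{proof}
We first choose the $t_i$ so that any $j$ of the translates $Y_i=Y-t_i$ meet in dimension at most $a-j$. Suppose that $t_1,\dots,t_{i-1}$ have been chosen. Pick a point $z\in A(\overline{K})$ on each geometric component of each intersection of the earlier translates. By Zariski density we can take $t_i\in\Lambda$ outside the finitely many sets $Y-z$. Then $Y_i$ contains none of those components, as required.

In particular, any $a+1$ of the $Y_i$ have empty intersection. So at each place, all but the $a$ largest of the numbers $\lambda_{Y,v}(P+t_i)$ are bounded by an $M_K$-constant. This gives
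\begin{equation}\label{eq:max}
\sum_{i}\lambda_{Y,v}(P+t_i)\le a\max_i\lambda_{Y,v}(P+t_i)+\gamma_v
\end{equation}
for an $M_K$-constant $(\gamma_v)$ independent of $P$.

Next we find one divisor through all the $Y_i$. Let $\tau_t$ denote translation by $t\in A(K)$. The very ample bundle $\tau_t^*\cA$ has a section which vanishes at no associated point of $Y$, and $\tau_t^*\cA\otimes\tau_{-t}^*\cA\cong\cA^{\otimes2}$. Multiplying by the $k$-th power of this section shows that
\[
h^0(Y-t,\cA^{\otimes k})=h^0(Y,\tau_{-t}^*\cA^{\otimes k})\le h^0(Y,\cA^{\otimes 2k})\le b\,k^{a-2}
\]
for all $k\ge1$, with $b\ge1$ independent of $t$ and $k$. Take $k=\lfloor\sqrt{bN}\rfloor+1$. Then
\[
h^0(A,\cA^{\otimes k})\ge k^a>Nb\,k^{a-2},
\]
so some non-zero section $s$ of $\cA^{\otimes k}$ vanishes on every scheme $Y_i$. Let $Z$ be its zero locus. For $P\notin Z$ we have
\[
\max_i\lambda_{Y,v}(P+t_i)\le-\log\norm{s(P)}_v+\gamma_v'
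\]
with another $M_K$-constant $(\gamma'_v)$. Inserting this in \eqref{eq:max} and summing over $v$, we obtain
\[
\sum_ih_Y(P+t_i)\le ak\abs{P}^2+O_N(1).
\]
We may take $c_Y=2a\sqrt b$.
\end{proof}

\subsection{Averaging over the lattice}

\begin{proposition}\label{prop:gcd}
Let $Y\subset A$ be a closed subscheme of codimension at least 2, and let $\epsilon>0$. Then the set
\[
\cE(T)=\{Q\in\Lambda(T)\setminus Y: h_Y(Q)>\epsilon T^2\}
\]
has $o(T^r)$ elements.
\end{proposition}
\begin{proof}
If $Y$ is empty then $h_Y$ is bounded. Otherwise fix $N$, take $t_i$ and $Z$ from Lemma \ref{lem:translates}, and let $T\ge\max_i\abs{t_i}$. Sum the inequality of that lemma over $P\in\Lambda(2T)\setminus Z$.

Every term on the left is non-negative. A pair $(Q,i)$ with $Q\in\cE(T)$ contributes a term larger than $\epsilon T^2$, through $P=Q-t_i$, unless $Q-t_i\in Z$. By \eqref{eq:closed}, only $O_N(T^{r-1})$ pairs are lost in this way. Hence
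\[
\epsilon T^2\bigl(N\,\#\cE(T)-O_N(T^{r-1})\bigr)\le\#\Lambda(2T)\bigl(4c_Y\sqrt N\,T^2+O_N(1)\bigr).
\]
It follows that
\[
\limsup_{T\to\infty}\frac{\#\cE(T)}{\#\Lambda(T)}\le\frac{2^{r+2}c_Y}{\epsilon\sqrt N}.
\]
The left side does not depend on $N$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almost}]
After replacing $\cF$ by a power, we may assume that it is very ample. Pull back a basis of its sections to $U$. The resulting sections extend to sections of $\cG$ on $A$, and they cut out a subscheme $Y$ supported in $A\setminus U$. By the product formula,
\begin{equation}\label{eq:defect}
h_\cF(\phi(P))=h_\cG(P)-h_Y(P)+O(1)\quad\text{for }P\in U(K).
\end{equation}
The upper bound follows from $h_Y\ge0$. The lower bound follows from \eqref{eq:closed} and Proposition \ref{prop:gcd}, applied with $\epsilon/2$.
\end{proof}

\section{Results for rigid points}

Let $\Sigma\subset\Pic(C)$ be the set of classes of rigid points of degree $d$. Each class in $\Sigma$ contains exactly one effective divisor, so $N_{d,1}(B)$ is the number of $L\in\Sigma$ with $H(L)\le B$.

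\subsection{The classes of rigid points}
Write $\cW_e$ for the set of effective classes of degree $e$ in $\Pic(C)$. If it is non-empty, we can translate $W_e$ into $J$ and apply Theorem \ref{thm:faltings} with $G=\Pic^0(C)$. This shows that $\cW_e$ is a finite union of cosets
\begin{equation}\label{eq:coset}
w+(\Pic^0(C)\cap A(K))\quad\text{with}\quad w+A\subset W_e.
\end{equation}
For $e=d$, any such coset which meets $\Sigma$ has rank at most $\rho$. In particular $\Sigma$ is finite if $\rho=0$. Until Theorem \ref{thm:rigid} we assume that $\Sigma$ is non-empty and $\rho\ge1$.

\begin{df}
A subset of $\Pic(C)$ is \emph{negligible} if it lies in a finite union of cosets of subgroups of rank less than $\rho$. A coset $\Gamma$ of a free subgroup $\Lambda\subset\Pic^0(C)$ of rank $\rho$ is \emph{good} if
\begin{itemize}
\item $\Gamma\subset\cW_d$ and $\Gamma\setminus\Sigma$ is negligible;
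\item the Zariski closure of $\Lambda$ in $J$ is connected.
\end{itemize}
\end{df}

By Lemma \ref{lem:NT}, a negligible set contains only $O((\log B)^{(\rho-1)/2})$ classes $L\in\cW_d$ with $H(L)\le B$. Counting lattice points shows that a coset of rank $\rho$ is not negligible, so every good coset meets $\Sigma$.

\begin{lemma}\label{lem:cosets}
There are good cosets $\Gamma_1,\dots,\Gamma_l$, with $l\ge1$, such that the set $\Sigma\setminus\bigcup_i\Gamma_i$ and the sets $\Gamma_i\cap\Gamma_j$ for $i\ne j$ are negligible.
\end{lemma}
\begin{proof}
We have $\Sigma=\cW_d\setminus\cR$, where
\[
\cR=\{L\in\cW_d:h^0(L)\ge2\}\cup\bigcup_{0<e<d}(\cW_e+\cW_{d-e}).
\]
The condition $h^0\ge2$ is closed, and a sum of two cosets is a coset. So by Theorem \ref{thm:faltings}, $\cR$ is a finite union of cosets of subgroups $G_1,\dots,G_u$ of $\Pic^0(C)$.

Among the cosets \eqref{eq:coset} which make up $\cW_d$, discard those which miss $\Sigma$ or have rank less than $\rho$. Let $w+G$ be one of the others; it has rank $\rho$. Choose a torsion-free subgroup $\Lambda\subset G$ of finite index, with connected Zariski closure, and contained in every $G_j$ for which $G\cap G_j$ has rank $\rho$. Then each coset of $\Lambda$ in $w+G$ either lies in $\cR$ or meets $\cR$ in a negligible set. The cosets of the second kind are good. Together they cover $\Sigma$ up to a negligible set.

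Now replace each of the finitely many groups $\Lambda$ by the intersection of those commensurable with it, subdivide the cosets accordingly, and remove repetitions. The new cosets are still good. Any two of them are either disjoint or belong to incommensurable groups, so their intersection is negligible.

To see that $l\ge1$, we show that $\Sigma$ is not negligible. Take $x$ and $A$ attaining $\rho$ in Definition \ref{df:count}. The group $G=\Pic^0(C)\cap A(K)$ has rank $\rho$, and $[x]+G\subset\cW_d$. Subgroups of a finitely generated abelian group are closed in the profinite topology, so $\cR$ is closed. Since $[x]\notin\cR$, there is an integer $k\ge1$ such that $[x]+kG$ misses $\cR$. This coset lies in $\Sigma$ and has rank $\rho$.
\end{proof}

\begin{remark}
In contrast with Lemma \ref{lem:one}, a positive proportion of a family can be reducible. For example, let $C\to E'\to E$ be a cover of an elliptic curve followed by an isogeny of degree at least 2. The fibres of $C\to E$ are reducible over the image of $E'(K)$, which has finite index in $E(K)$.
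\end{remark}

\subsection{Counting in a good coset}
Let $\Gamma=[x]+\Lambda$ be a good coset, with $x$ rigid, and let $A$ be the Zariski closure of $\Lambda$. Then $[x]+A\subset W_d$. The Abel--Jacobi map $X\to W_d$ is an isomorphism over the open set where $h^0=1$, and this set contains $[x]$. We therefore have a rational map
\[
\phi\colon A\dashrightarrow X,
\]
which sends $P$ to the effective divisor in the class $[x]+P$ whenever that divisor is unique. Let $q_\Gamma$ be the quadratic form attached to $\phi$ and $\cF=\cN$ as in Theorem \ref{thm:almost}. Let $R_\Gamma$ be the determinant of the symmetric matrix representing $q_\Gamma$ on a basis of $\Lambda$.

\begin{proposition}\label{prop:coset}
The form $q_\Gamma$ is positive definite on $\Lambda\otimes\RR$, and
\[
\#\{L\in\Gamma\cap\Sigma:H(L)\le B\}\sim\frac{\omega_\rho}{\sqrt{R_\Gamma}}\,(m\log B)^{\rho/2}.
\]
\end{proposition}
\begin{proof}
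Let $\Lambda'$ be the set of $P\in\Lambda$ with $[x]+P\in\Sigma$. It contains all but $O(T^{\rho-1})$ points of $\Lambda(T)$. Put $t=m\log B$. By Lemma \ref{lem:N}, we have to count the $P\in\Lambda'$ with $h_\cN(\phi(P))\le t$.

Lemma \ref{lem:NT} and the upper bound of Theorem \ref{thm:almost} give constants $c_6,c_7>0$ such that
\begin{equation}\label{eq:sandwich}
\abs{P}^2\le c_6h_\cN(\phi(P))+c_7\le c_6\,q_\Gamma(P)+O(\abs{P}+1)
\end{equation}
for $P\in\Lambda'$. Every non-empty open cone in $\Lambda\otimes\RR$ contains arbitrarily large elements of $\Lambda'$. Hence $c_6\,q_\Gamma\ge\abs{-}^2$ on $\Lambda\otimes\RR$, and $q_\Gamma$ is positive definite. In particular
\[
\#\{P\in\Lambda':q_\Gamma(P)\le t\}\sim\omega_\rho R_\Gamma^{-1/2}t^{\rho/2}.
\]

Let $0<\epsilon<1$ and let $t$ be large. By the upper bound of Theorem \ref{thm:almost}, every $P\in\Lambda'$ with $q_\Gamma(P)\le(1-\epsilon)t$ is counted. Conversely, by \eqref{eq:sandwich} every counted point lies in $\Lambda(T)$, where $T^2=2c_6t$. By the lower bound of Theorem \ref{thm:almost}, all but $o(t^{\rho/2})$ of them satisfy $q_\Gamma(P)\le(1+2c_6\epsilon)t$. Letting $\epsilon$ tend to 0 gives the result.
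\end{proof}

\begin{theorem}\label{thm:rigid}
Suppose that $C$ has a rigid point of degree $d$. Then
\[
N_{d,1}(B)\sim c_{d,1}(\log B)^{\rho/2}
\]
with $c_{d,1}>0$. If $\rho=0$ then $c_{d,1}=\#\Sigma$. Otherwise, with the cosets of Lemma \ref{lem:cosets},
\[
c_{d,1}=\omega_\rho\,m^{\rho/2}\sum_{i=1}^lR_{\Gamma_i}^{-1/2}.
\]
\end{theorem}
\begin{proof}
If $\rho=0$ then $\Sigma$ is finite. Otherwise add up the counts of Proposition \ref{prop:coset} over the $\Gamma_i$. The classes which are missed or counted more than once form a negligible set.
\end{proof}

\subsection{The asymptotic formula in every degree}
We can now state our main result.

\begin{corollary}\label{cor:main}
Let $C/K$ be a smooth, projective, geometrically integral curve over a number field, having a point of degree $d$.
\begin{enumerate}
\item Suppose that there is a $K$-morphism $C\to\PP^1$ of degree $d$. Let $n\ge2$ be the largest value of $h^0$ on base-point-free classes of degree $d$ in $\Pic(C)$. Then
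\[
N_d(B)\sim\Bigl(\sum_{L\in\mathcal{L}_n}c(L)\Bigr)B^n.
\]
\item Suppose that there is no such morphism. Then
\[
N_d(B)\sim c_{d,1}(\log B)^{\rho/2}.
\]
\end{enumerate}
In both cases the leading constant is finite and positive.
\end{corollary}
\begin{proof}
Since $K$ is infinite, a base-point-free system of positive degree contains a base-point-free pencil over $K$. So such a morphism exists exactly when $\mathcal{L}_n$ is non-empty for some $n\ge2$. Now apply Theorems \ref{thm:moving} and \ref{thm:rigid} to the terms of $N_d=N_{d,1}+\dots+N_{d,d+1}$.
\end{proof}

\section{A worked example}\label{sec:example}

Let $C$ be the hyperelliptic curve $y^2=f(t)$, where $f\in K[t]$ is separable of degree $2g+1\ge5$. Let $M=\OO(2\infty)$, with the standard metric given by $1$ and $t$. Assume that $J$ is simple over $K$ and that $J(K)$ has rank $r\ge1$. Let $\Theta$ be the theta divisor. Write $\Reg$ for the determinant of the N\'eron--Tate height of $2\Theta$, taken relative to $K$, on $J(K)$ modulo torsion.

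\begin{theorem}\label{thm:hyperelliptic}
We have
\[
N_{g,1}(B)\sim\frac{\omega_r\,\#J(K)_{\mathrm{tors}}}{\sqrt{\Reg}}\,(2\log B)^{r/2}.
\]
If $g$ is odd then $N_g=N_{g,1}$. If $d$ is odd and $d<g$ then $N_d$ is bounded. In all other cases $N_d(B)\sim c_dB^n$ with $c_d>0$, where
\[
n=\begin{cases}
d/2+1&\text{if $d$ is even and $d\le2g$},\\
d-g+1&\text{otherwise.}
\end{cases}
\]
\end{theorem}
\begin{proof}
Since $J$ is simple, every infinite subgroup of $J(K)$ is Zariski dense. By Theorem \ref{thm:faltings}, a proper closed subset of $J$ has finitely many rational points. Thus $\cW_e$ is finite for $e<g$.

Take $d=g$. Every class of degree $g$ is effective, and the locus $h^0\ge2$ has codimension 2. So the set $\cR$ in the proof of Lemma \ref{lem:cosets} is finite, and $\rho=r$. For the $\Gamma_i$ we may take the $\#J(K)_{\mathrm{tors}}$ cosets of a free complement of the torsion subgroup. The bundle $\cN$ corresponds to twice the divisor $\{D:D\ge\infty\}$. Outside codimension 2, the map $\phi$ identifies this divisor with a translate of $\Theta$. Hence each $q_{\Gamma_i}$ is the N\'eron--Tate height of $2\Theta$. As $m=2$, Theorem \ref{thm:rigid} gives the first formula.

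If $d$ is even and $d\le2g$, then $d\infty$ is base-point-free with $h^0=d/2+1$. This value is maximal by the theorems of Clifford and Riemann--Roch.

A special base-point-free class on $C$ is a multiple of $2\infty$. So if $d$ is odd or $d>2g$, every base-point-free class of degree $d$ has $h^0=d-g+1$. For odd $d\le g$ it follows that all points of degree $d$ are rigid; for $d<g$ they are then finite in number, because $\cW_d$ is finite. For $d>g$, a general class of degree $d$ is base-point-free, and such classes exist over $K$ because $J(K)$ is Zariski dense. We conclude by Corollary \ref{cor:main}.
\end{proof}

Consider the curve
\[
y^2=4t^7-4t+1
\]
of genus 3 over $\QQ$. Stoll \cite{Sto17} shows that $J(\QQ)$ is free of rank 4. The polynomial is irreducible by its 2-adic Newton polygon, and it has exactly three real roots. Its discriminant is $2^{12}\cdot190279433$, which is not a square. So its Galois group is $S_7$. This group acts irreducibly on $J[2]$, and hence $J$ is simple over $\QQ$. Theorem \ref{thm:hyperelliptic} gives the following main terms.
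\[
\begin{array}{c|ccccc}
d&2&3&4&5&d\ge6\\ \hline
\rule{0pt}{4ex}N_d(B)\sim&c_2B^2&\dfrac{2\pi^2}{\sqrt{\Reg}}(\log B)^2&c_4B^3&c_5B^3&c_dB^{d-2}
\end{array}
\]

\begin{remark}\label{rk:unbounded}
For $d=g$ in Theorem \ref{thm:hyperelliptic}, the term $h_Y$ in \eqref{eq:defect} is unbounded. Indeed, the Abel--Jacobi map has a fibre of positive dimension over $[g\infty]$, so $Y$ contains the corresponding rational point. This point is a $v$-adic limit of other points of $J(K)$, and only finitely many of those lie on $Y$. So already for the cubic points above, the height does not agree with a canonical height up to a bounded amount.
\end{remark}

\end{document}
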